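\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\kp}{\mathfrak p}
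\newcommand{\kt}{\mathfrak t}
\newcommand{\ka}{\mathfrak a}
\newcommand{\km}{\mathfrak m}
\newcommand{\kn}{\mathfrak n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bs}{\backslash}
\newcommand{\res}{\mathrm{res}}

\title{A higher index theorem on finite-volume\\ locally symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected, real semisimple Lie group, $K<G$ a maximal compact subgroup and $\Gamma<G$ a lattice. For $G$ of real rank $1$, Guo, Hochs and Wang paired a higher index of Dirac operators on $G/K$ with the invariant terms in the Selberg trace formula. We prove an index theorem of this kind in every rank and for every lattice. It computes the pairings with all orbital integrals, semisimple or not, and the $L^2$-index on $\Gamma\bs G/K$. For every regular weight, the $L^2$-index is given by the same formula as in the compact case, with each volume of a centraliser replaced by a Fourier transform of the unipotent elements that accompany the corresponding elliptic element. For singular weights, one averages over the adjacent Weyl chambers and subtracts a contribution of the continuous spectrum. We express that contribution in terms of scattering operators if $\Gamma$ is a congruence subgroup.
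\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected, real semisimple Lie group with finite centre and no compact factors. Let $K<G$ be a maximal compact subgroup and $\Gamma<G$ a lattice. A representation $W$ of a double cover of $K$ determines a Dirac operator $D_W$ on $G/K$, and hence an operator $D_W^\Gamma$ on $\Gamma\bs G/K$. The $L^2$-kernel of $D_W^\Gamma$ is finite-dimensional \cite{Mos}, so there is an index even if the space is noncompact. For sufficiently regular $W$ it is, up to a sign, the multiplicity of a single discrete series representation in $L^2(\Gamma\bs G)$. The difficulty in computing it lies in the cusps.

In real rank $1$, the index was computed by Barbasch and Moscovici \cite{BM} for neat lattices. Song \cite{Song} treated general arithmetic lattices in real rank $1$, together with Hecke operators. Guo, Hochs and Wang \cite{GHW} lifted the theorem of \cite{BM} to $K$-theory. They constructed an index of $D_W$ over a Schwartz algebra of $G$ and paired it with the invariant terms in the trace formula. Their result for the non-semisimple terms needs real rank $1$ and a condition on $\Gamma$ at the cusps, and its last part also needs a regularity condition on the weight.

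The results we know of in higher rank concern particular operators, spaces or lattices. M\"uller \cite{Mu87} dealt with cusps of rank one, Stern \cite{St89,St90} with arithmetic quotients of Hermitian symmetric spaces, Arthur \cite{Ar89} with the de Rham operator, and Wakatsuki \cite{Wak} with holomorphic Siegel cusp forms. For a class of congruence subgroups, Deitmar \cite{Dei} expressed the index in terms of Arthur's global coefficients, which are not known in general. Also for congruence subgroups, Ferrari \cite{Fer} and Peng \cite{Peng} obtained index and multiplicity formulas that are sums over endoscopic groups and involve transfers of Hecke operators.

In this paper we put no condition on the rank of $G$ or on the lattice $\Gamma$. We compute
\begin{itemize}
\item the pairing of the higher index with the orbital integral of any element of $G$ (Theorem \ref{thm orb});
\item the index of $D_W^\Gamma$ for every regular weight (Theorem \ref{thm main}(a));
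\item the index of $D_W^\Gamma$ for singular weights, up to a contribution of the continuous spectrum, as in \cite{BM} (Theorem \ref{thm main}(b) and (c)).
\end{itemize}
The formula is simplest if $\Gamma$ is neat and the parameter $\Lambda$ of $W$ is regular. With $d_\Lambda$ the signed formal degree, it then reads
\begin{equation}\label{eq intro}
\ind(D_W^\Gamma)=d_\Lambda\, v(\Lambda),\qquad
v(\xi)=\int_{\Gamma\bs G}\ \sum_{\gamma\in\Gamma\text{ unipotent}} e^{\xi(\log(x^{-1}\gamma x))}\,dx .
\end{equation}
The integral converges as a distribution on the regular elliptic elements $\xi\in i\kg^*$, and $d_\Lambda v(\Lambda)$ is a polynomial in $\Lambda$ on each Weyl chamber. The term $\gamma=e$ gives $\vol(\Gamma\bs G)d_\Lambda$.

The proof for regular weights uses neither adeles nor the trace formula. We show that
\begin{enumerate}
\item the integrated supertrace of the heat kernel converges, and its time derivative is a sum of such supertraces for Levi subgroups;
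\item as a consequence, the index at $n\Lambda$ is a polynomial in $n$ on an arithmetic progression that starts at $n=1$;
\item as $n\to\infty$, the index at $n\Lambda$ satisfies our formula up to an error $O(n^{-\infty})$.
\end{enumerate}
Several ideas here come from elsewhere. Very cuspidal index functions appear in Labesse's work \cite{Lab}. Turning the variation of a heat supertrace into a boundary term is the method of \cite{APS,Mu87,St90}. Shintani \cite{Shi} evaluated unipotent contributions by Fourier analysis, and polynomiality is used in \cite{Wak} to pass from large weights to small ones. The third step rests on Rossmann's formula \cite{Ros}, and takes the microlocal view of the orbit method developed in \cite{NV}.

One point is left open. For singular weights, we identify the contribution of the continuous spectrum with a scattering trace only for congruence subgroups. For other lattices we obtain it as a limit of heat supertraces.

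\section{The higher index}

\subsection{Dirac operators}\label{sec Dirac}

Let $\kg=\kk\oplus\kp$ be the Cartan decomposition, $\theta$ the Cartan involution, and $\langle\cdot,\cdot\rangle$ the inner product on $\kg$ given by $\theta$ and the Killing form. We assume that $\dim\kp=2q$ is even. Let $S=S^+\oplus S^-$ be the spinor module of $\kp$, with Clifford action $c$, so $c(X)^2=-|X|^2$. Let $W$ be an irreducible representation of the spin double cover of $K$ such that $V=S\otimes W$ is a representation $\pi$ of $K$. Elements of $\mathcal U(\kg)$ act on functions as left-invariant differential operators. For an orthonormal basis $\{X_i\}$ of $\kp$, the Dirac operator is
\[
D_W=\sum_i X_i\otimes c(X_i)\qquad\text{on }(C^\infty(G)\otimes V)^K .
\]
Write $(e^{-tD_W^2}u)(x)=\int_G\kappa_t(x^{-1}y)u(y)\,dy$, and put $f_t=\str\kappa_t$. By Parthasarathy's formula \cite{Par}, $D_W^2$ differs from minus the Casimir operator $\Omega$ by a constant. So $\kappa_t$ commutes with the commutant of $\pi(K)$, and therefore takes values in the linear span of $\pi(K)$.

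We often use the following observation, in which $A\in\End(V)$ is even:
\begin{equation}\label{eq str0}
\str A=0\quad\text{if $A$ commutes with $c(Y)$ for some nonzero $Y\in\kp$.}
\end{equation}
If $\rank(G)>\rank(K)$, then every $k\in K$ fixes a nonzero vector in $\kp$, so $f_t=0$. All pairings below then vanish; for semisimple orbital integrals this was expected in \cite[\S5.4]{GHW}. \emph{From now on, $\rank(G)=\rank(K)$.}

Fix a maximal torus $T<K$, with Weyl group $W_K$. Let $R^+$ be a positive system in the set $R$ of roots of $(G,T)$, with compact and noncompact parts $R_c^+$ and $R_n^+$. Let $\rho$ and $\rho_c$ be the half sums of $R^+$ and $R_c^+$. We write $\Delta$, $\Delta_c$ and $\Delta_n$ for the products of $e^{\alpha/2}-e^{-\alpha/2}$ over $R^+$, $R_c^+$ and $R_n^+$. We grade $S$ so that its supercharacter is $\Delta_n$. If $\lambda$ is the highest weight of $W$, then $\Lambda=\lambda+\rho_c$ is the \emph{parameter} of $W$. It is \emph{regular} if $(\Lambda,\alpha)\neq0$ for all $\alpha\in R$. With $\square=\Omega+|\rho|^2$, we have $D_W^2=|\Lambda|^2-\square$.

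\subsection{Pairings with traces}

Let $d(g)$ be the distance from $eK$ to $gK$. Let $\cS(G)$ be the Fr\'echet algebra of smooth functions on $G$ all of whose left and right derivatives are $O(e^{-ad(g)})$ for all $a$. Put $\mathcal A=(\cS(G)\otimes\End(V))^{K\times K}$. In \cite{GHW}, a class $\ind_G(D_W)\in K_0(\mathcal A)$ is constructed from an idempotent built out of heat operators. We need one property of it; see \cite[\S4.2 and \S5.6]{GHW}. If $\tau$ is a continuous, conjugation-invariant functional on $\cS(G)$, then $\tau\circ\tr_V$ is a continuous trace on $\mathcal A$, and
\begin{equation}\label{eq pairing}
\langle\tau,\ind_G(D_W)\rangle=\tau(f_t)\qquad\text{for all }t>0 .
\end{equation}
More generally, the pairing with any continuous trace on $\mathcal A$ is the difference of its values on the even and odd parts of $\kappa_t$.

\section{Index theorems}

\subsection{Geometric and spectral traces}

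For $g\in G$, the centraliser $G_g$ is unimodular. Given a Haar measure on it, put
\[
\tau_g(f)=\int_{G_g\bs G}f(x^{-1}gx)\,dx .
\]
Write $L^2(\Gamma\bs G)=L^2_d\oplus L^2_c$ for the decomposition into the discrete and the continuous spectrum. For $F\in\mathcal A$, let $\tau_d(F)$ be the trace of $F$ acting on $(L^2_d\otimes V)^K$.

\begin{lemma}\label{lem traces}
For every $g\in G$, the functional $\tau_g$ is continuous on $\cS(G)$. For every lattice $\Gamma$, the functional $\tau_d$ is a continuous trace on $\mathcal A$, and $\langle\tau_d,\ind_G(D_W)\rangle=\ind(D_W^\Gamma)$.
\end{lemma}
This is proved in Subsection \ref{sec cts}.

Let $\cK^c_t$ be the kernel of $e^{-t(D_W^\Gamma)^2}$ on $(L^2_c\otimes V)^K$. We will show that the limit
\begin{equation}\label{eq r}
r(W)=\lim_{t\to\infty}\int_{\Gamma\bs G}\str\cK^c_t(x,x)\,dx
\end{equation}
exists. It is the contribution of the continuous spectrum at zero.

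We call $\Gamma$ a \emph{congruence subgroup} if $G=\mathbf G(\R)$ for a simply connected group $\mathbf G$ over $\Q$, and $\Gamma=\mathbf G(\Q)\cap K_f$ for a compact open subgroup $K_f<\mathbf G(\mathbb A_f)$. In that case, put $\tilde f=f\otimes\vol(K_f)^{-1}1_{K_f}$, and in the notation of \cite{FLM} define
\[
\tau_{\res}(f)=\sum_{[M]\neq[\mathbf G]}\frac1{|W(M)|}\sum_{w\in W(M)_{\mathrm{reg}}}\frac{\Tr\bigl(M(P,w)\rho(P,0,\tilde f)\bigr)}{|\det(w-1)_{\ka_M}|}.
\]
Here $[M]$ runs over the conjugacy classes of proper rational Levi subgroups, and $P$ is a parabolic subgroup with Levi factor $M$. The representation $\rho(P,0)$ is induced from the discrete spectrum of $M$, and $M(P,w)$ is the scattering operator at $0$. The set $W(M)_{\mathrm{reg}}$ consists of the elements without nonzero fixed vectors in $\ka_M$. The functional $\tau_{\res}$ is continuous on $\cS(G)$ by \cite[Corollary 1]{FLM}. It is conjugation-invariant because $M(P,w)$ commutes with $\rho(P,0)$.

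\subsection{Fourier transforms of nilpotent elements}\label{sec FT}

Let $s\in T$. Let $R_s\subset R$ be the root system of $G_s$, with positive part $R_s^+$ and half sum $\rho_s$. Let $W_s$ be the stabiliser of $s$ in $W_K$, and $2q_s=\dim(G_s/K_s)$. Put
\[
d^s_\mu=\prod_{\alpha\in R_s^+}\frac{(\mu,\alpha)}{(\rho_s,\alpha)}\qquad(\mu\in i\kt^*).
\]
We normalise Haar measure on $G_s$ so that the formal degrees of the discrete series of its identity component are the numbers $|d^s_\mu|$.

Let $\cE_s\subset i\kg_s^*$ be the open cone of regular elliptic elements, that is, of $G_s$-conjugates of elements $\mu\in i\kt^*$ with $d^s_\mu\ne0$. Let $\cD_s$ be the space of functions
\[
\psi(X)=\int_{i\kg_s^*}\hat\psi(\xi)e^{\xi(X)}\,d\xi,\qquad\hat\psi\in C_c^\infty(\cE_s),
\]
on $\kg_s$. We call a continuous linear functional $\vartheta$ on $\cD_s$ \emph{nilpotent} if it is $G_s$-invariant and $\vartheta(Q\psi)=0$ for all $\kg_s$-invariant polynomials $Q$ with $Q(0)=0$. Then $\vartheta(\psi)=\int\hat\psi\,v\,d\xi$ for an invariant distribution $v$ on $\cE_s$. Put
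\[
p_\vartheta(\mu)=d^s_\mu\,v(\mu).
\]
By Harish-Chandra's formula for radial parts \cite[Part I]{Var}, $p_\vartheta$ is annihilated by all constant coefficient operators without constant term that are invariant under the Weyl group of $R_s$. So \emph{$p_\vartheta$ is a harmonic polynomial on each chamber of $R_s$}. On the walls, we define $p_\vartheta(\mu)$ as the mean of the values at $\mu$ of the polynomials of the adjacent chambers. Equivalently, it is the limit of the averages of $p_\vartheta$ over small balls centred at $\mu$. The local terms in our theorems are
\begin{equation}\label{eq L}
L_s(\vartheta;\Lambda)=\frac{(-1)^{q+q_s}}{|W_s|}\sum_{w\in W_K}\det(w)\frac{e^{w\Lambda-\rho}(s)\,p_\vartheta(w\Lambda)}{\prod_{\alpha\in R^+\setminus R_s}(1-e^{-\alpha}(s))}.
\end{equation}

We use two kinds of nilpotent functionals. The first is the orbital integral
\[
\mu_X(\psi)=\int_{(G_s)_X\bs G_s}\psi(\Ad(z^{-1})X)\,dz
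\]
of a nilpotent element $X\in\kg_s$. It is a homogeneous Radon measure \cite{Rao}, and so it is tempered. Its Fourier transform is an invariant eigendistribution on all of $i\kg_s^*$. Since $\kt$ has no real roots, Harish-Chandra's regularity theorem \cite[Part I]{Var} implies that $p_{\mu_X}$ is the same polynomial on all chambers.

The second kind comes from $\Gamma$. An element $\gamma\in\Gamma$ is \emph{quasi-unipotent} if it has a unipotent power. Its semisimple part $\gamma_{ss}$ then has finite order, but need not lie in $\Gamma$. Let $\Sigma_\Gamma\subset T$ be a set of representatives of the $G$-conjugacy classes of these semisimple parts. For $s\in\Sigma_\Gamma$ and $x\in G$, put
\[
\cN_s(x)=\{X\in\kg_s\text{ nilpotent};\ xs\exp(X)x^{-1}\in\Gamma\},\qquad
Y_s=\{x\in G;\ \cN_s(x)\neq\emptyset\}.
\]
The set $Y_s$ is a countable union of cosets $xG_s$, so it inherits a measure from $G_s$. The quotient $\Gamma\bs Y_s$ is the disjoint union of the spaces $\Gamma_{s'}\bs G_{s'}$, over the $\Gamma$-classes of semisimple parts $s'$ conjugate to $s$. Define
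\begin{equation}\label{eq theta}
\vartheta_s(\psi)=\int_{\Gamma\bs Y_s}\Bigl(\sum_{X\in\cN_s(x)}\psi(X)\Bigr)dx .
\end{equation}

\begin{proposition}\label{prop theta}
The set $\Sigma_\Gamma$ is finite. For $s\in\Sigma_\Gamma$ and $\psi\in\cD_s$, the expression in brackets in \eqref{eq theta} is integrable, and $\vartheta_s$ is a nilpotent functional.
\end{proposition}
This is proved in Subsection \ref{sec nilp}.

\subsection{Index theorems: orbital integrals and lattices}

\begin{theorem}[Index theorem for orbital integrals]\label{thm orb}
Let $g\in G$ have Jordan decomposition $g=s\exp(X)$. If $s$ is not elliptic, then $\langle\tau_g,\ind_G(D_W)\rangle=0$. If $s\in T$, then
\[
\langle\tau_g,\ind_G(D_W)\rangle=L_s(\mu_X;\Lambda).
\]
Here the same Haar measure on $G_g=(G_s)_X$ is used on both sides.
\end{theorem}

\begin{theorem}[Index theorem for lattices]\label{thm main}
Let $\Gamma<G$ be any lattice.
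\begin{enumerate}
\item[(a)] If $\Lambda$ is regular, then $D_W^\Gamma$ is Fredholm, and
\[
\langle\tau_d,\ind_G(D_W)\rangle=\ind(D_W^\Gamma)=\sum_{s\in\Sigma_\Gamma}L_s(\vartheta_s;\Lambda).
\]
\item[(b)] For every $\Lambda$, the limit \eqref{eq r} exists, and
\[
\ind(D_W^\Gamma)+r(W)=\sum_{s\in\Sigma_\Gamma}L_s(\vartheta_s;\Lambda).
\]
\item[(c)] If $\Gamma$ is a congruence subgroup, then $r(W)=\langle\tau_{\res},\ind_G(D_W)\rangle$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $X=0$ we have $p_{\mu_X}(\mu)=d^s_\mu$, and Theorem \ref{thm orb} is the known formula for semisimple elements. If $\Gamma\bs G$ is compact, then $\vartheta_s(\psi)=\vol(\Gamma\bs Y_s)\psi(0)$, and Theorem \ref{thm main} is the orbifold index theorem. If all quasi-unipotent elements of $\Gamma$ are unipotent, then $\Sigma_\Gamma=\{e\}$, and part (a) is \eqref{eq intro}. In general, part (a) shows that the index is a quasi-polynomial in $\Lambda$ on each open Weyl chamber, however close to the walls $\Lambda$ is.
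\end{remark}

\begin{example}
Let $G=\mathrm{SL}(2,\R)$, and suppose that $\Sigma_\Gamma=\{e\}$. Let $\Gamma\bs G/K$ have hyperbolic area $a$ and $l$ cusps. Write $\Lambda=(k-1)\alpha/2$, with $\alpha$ the positive root. The identity contributes $a/4\pi$ to $v(\Lambda)$. By Poisson summation, each cusp contributes $\zeta(0)/|k-1|$. So for $k\ne1$,
\[
\ind(D_W^\Gamma)=(k-1)\frac a{4\pi}-\frac l2\sgn(k-1).
\]
For $k\geq3$, this is the dimension of the space of cusp forms of weight $k$.
\end{example}

Theorems \ref{thm orb} and \ref{thm main} are proved in Subsection \ref{sec proofs}.

\section{Traces and estimates in the cusps}

We write $C$ for large and $\delta$ for small positive constants, which may change from line to line. They do not depend on the order of differentiation $k$; constants $C_k$ may.

\subsection{Continuity of the traces}\label{sec cts}

\begin{proof}[Proof of Lemma \ref{lem traces}]
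The invariant measure on the conjugacy class $\mathcal O$ of $g$ is finite on compact subsets of $G$ \cite{Rao}. To bound its growth, we may pass to the semi-algebraic group $\Ad(G)$. Let $B$ be a compact semi-algebraic neighbourhood of the semisimple part of $g$. Every $h\in\overline{\mathcal O}$ is conjugate to an interior point of $B$. So $h\mapsto\min\{\|x\|;\ x^{-1}hx\in B\}$ is a locally bounded semi-algebraic function on the closed set $\overline{\mathcal O}$, and hence has polynomial growth. Therefore $\{h\in\mathcal O;\ d(h)\le r\}$ is covered by $Ce^{Cr}$ conjugates of a fixed compact set. This gives
\begin{equation}\label{eq orb growth}
\tau_g(e^{-Cd})<\infty,
\end{equation}
so $\tau_g$ is continuous.

By M\"uller's theorem \cite{Mu89}, every $K$-finite function in $\cS(G)$ acts on $L^2_d$ as a trace-class operator. The resulting map from $\mathcal A$ to the trace-class operators is continuous for the operator norm. By the closed graph theorem, it is continuous for the trace norm. The pairing of $\tau_d$ with the index is the supertrace of the heat operator on $(L^2_d\otimes V)^K$. This is the index of $D_W^\Gamma$ on that space, which contains the whole $L^2$-kernel \cite[Theorem 2.1]{Mos}.
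\end{proof}

\subsection{Reduction theory}

To argue by induction we need a slightly larger class of groups. We call $G$ \emph{admissible} if $G=ZG_1$, where $Z$ is a compact central subgroup and $G_1$ is a connected semisimple group with finite centre and a compact Cartan subgroup. We allow compact factors, and $G_1=\{e\}$. The groups $K$ and $T$ then contain $Z$, and every element of $K$ is conjugate to an element of $T$. In place of the Killing form we use any invariant form that is positive on $\kp$ and negative on $\kk$. Up to the end of Subsection \ref{sec small}, $G$ is admissible and $\Gamma<G$ is a lattice.

For $x\in G$, put $|x|=\min_{\gamma\in\Gamma}d(\gamma x)$ and $\nu(x)=\#\{\gamma\in\Gamma;\ d(x^{-1}\gamma x)\le2\}$. A ball of radius $1$ contains at most $\nu(x)$ points $\gamma xK$, counted with multiplicity. So for a fixed large $C_0$ and all $x,y\in G$,
\begin{equation}\label{eq count}
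\sum_{\gamma\in\Gamma}e^{-C_0d(x^{-1}\gamma y)}\le C\nu(x)\le Ce^{C|x|}.
\end{equation}

Let $P=MAN$ be a $\Gamma$-cuspidal parabolic subgroup, where $MA$ is $\theta$-stable and $A$ is the split component determined by $\Gamma$. Then $\Gamma_N=\Gamma\cap N$ is cocompact in $N$, we have $\Gamma\cap P\subset MN$, and the projection $\Gamma_M$ of $\Gamma\cap P$ is a lattice in $M$. Put
\[
\epsilon_P(x)=\|\Ad(x^{-1})|_{\kn}\|.
\]
The space $\Gamma\bs G$ is covered by finitely many Siegel sets. Let $\mathcal P$ be the finite set of proper cuspidal parabolic subgroups that are standard for one of them. We use the following consequences of reduction theory.
\begin{enumerate}
\item[(R1)] Outside a compact set, every point of $\Gamma\bs G$ has a representative $x$ with $\epsilon_P(x)\le e^{-\delta|x|}$ for some $P\in\mathcal P$. Given $\epsilon>0$, every point outside a larger compact set also has a representative $x=nmak$ such that $\epsilon_P(x)\le\epsilon$ and $m$ lies in a compact subset of $M$, for some $P\in\mathcal P$. Both compact sets in the second statement depend only on $\epsilon$.
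\item[(R2)] We have $\int_{|x|\le r}\nu(x)\,dx\le C(1+r)^C$. Indeed, on a Siegel set $\nu$ is at most a constant times the modular function, which cancels against the Haar measure.
\item[(R3)] The space $\Gamma\bs G$ is exhausted by compact, $K$-invariant manifolds with corners $\Omega_r$, as $r\to\infty$. The boundary faces of $\Omega_r$ correspond to the $\Gamma$-classes of maximal cuspidal $P$, for which $\dim A=1$. The face of $P$ is $(\Gamma\cap P)\bs NM_ra_rK$, where $a_r\in A$ and the compact sets $\Gamma_M\bs M_r$ exhaust $\Gamma_M\bs M$. It has volume at most $e^{Cr}$. Its points have representatives with $|x|\le Cr$ and $\epsilon_P(x)\le e^{-\delta r}$, for $P$ in a fixed finite set.
\end{enumerate}
For arithmetic groups, see \cite[\S6]{Ar78} and \cite{Sap}. For general lattices, see \cite{Lan,OW81} and \cite[\S3]{OW83}. The axioms used there hold for all lattices by \cite{GR,Mar}.

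\begin{lemma}\label{lem Zass}
\begin{enumerate}
\item[(a)] If $P\in\mathcal P$, $\gamma\in\Gamma$ and $\epsilon_P(x)\|\Ad(x^{-1}\gamma x)\|\le\delta$, then $\gamma\in P$.
\item[(b)] There are $\epsilon_0>0$ and $m_0\in\mathbb N$ such that $\gamma^{m_0}$ is unipotent whenever $\gamma\in\Gamma$ and $d(x^{-1}\gamma x)\le\epsilon_0$ for some $x\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix a basis $\{Y_i\}$ of $\kn$ in $\log\Gamma_N$. After conjugation by $x^{-1}$, the elements $\exp Y_i$ and $\gamma\exp(Y_i)\gamma^{-1}$ lie in a Zassenhaus neighbourhood of $e$. So they lie in a connected nilpotent subgroup \cite[Theorem 8.16]{Rag}. Hence $\kn$ and $\Ad(\gamma)\kn$ lie in the nilradical of one Borel subalgebra of $\kg_{\mathbb C}$. Taking orthogonal complements for the invariant form, we see that this Borel subalgebra lies in the complexified Lie algebras of both $P$ and $\gamma P\gamma^{-1}$. Conjugate parabolic subalgebras with a common Borel subalgebra are equal. So $\gamma\in P$.

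(b) Suppose that $d(x^{-1}\gamma x)\le\epsilon_0\le1$, and choose $x$ as in the second part of (R1), with $\epsilon$ small. (If $x$ lies in the compact set, take $P=M=G$.) Then $\gamma\in P$ by (a). Its image in $\Gamma_M$ moves a point of a fixed compact subset of $M/K_M$ by at most $\epsilon_0$. Only finitely many elements of $\Gamma_M$ can do so. If $\epsilon_0$ is small, they all have fixed points, and hence finite order. So $\gamma^{m_0}\in N$ for a fixed $m_0$.
\end{proof}

\subsection{Constant terms}

Let $L$ be a lattice in a nilpotent group $N$ with a left-invariant metric. For $\Phi\in C^\infty(L\bs N)$ with mean $\bar\Phi$, we have
\begin{equation}\label{eq Poinc}
\|\Phi-\bar\Phi\|_\infty\le\diam(L\bs N)^k\sup_{|Y_i|=1}\|Y_1\cdots Y_k\Phi\|_\infty .
\end{equation}
This is clear for $k=1$. It follows in general because derivatives have mean zero.

For $f\in\cS(G)$, let $\|f\|_k$ be the supremum of $e^{C(k+1)d(g)}|Af(g)|$, for $g\in G$ and $A$ in a basis of the elements of $\mathcal U(\kg)$ of degree at most $k$. Put
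\[
\cK_f(x)=\sum_{\gamma\in\Gamma}f(x^{-1}\gamma x),\qquad
\cK_{f,P}(x)=\frac1{\vol(\Gamma_N\bs N)}\sum_{\gamma\in(\Gamma\cap P)/\Gamma_N}\int_Nf(x^{-1}\gamma nx)\,dn .
\]

\begin{lemma}\label{lem const}
For a fixed cuspidal $P$, all $k\ge1$ and all $x$ with $\epsilon_P(x)\le1$,
\[
|\cK_f(x)-\cK_{f,P}(x)|\le C_k\|f\|_k\,e^{C|x|}\epsilon_P(x)^k .
\]
\end{lemma}
\begin{proof}
If $\gamma\notin P$, then $e^{Cd(x^{-1}\gamma x)}\geq\delta/\epsilon_P(x)$ by Lemma \ref{lem Zass}(a). By \eqref{eq count}, the sum of these terms satisfies the estimate. The remaining terms add up to $\Phi(e)$, where $\Phi(n)=\sum_{\gamma\in\Gamma\cap P}f(x^{-1}\gamma nx)$ is a function on $\Gamma_N\bs N$ with mean $\cK_{f,P}(x)$. Differentiating $\Phi$ along $Y\in\kn$ amounts to differentiating $f$ along $\Ad(x^{-1})Y$. Now use \eqref{eq count} and \eqref{eq Poinc}.
\end{proof}

For any parabolic subgroup $P=LN$ with $\theta$-stable Levi factor $L$, put
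\[
f^P(l)=|\det\Ad(l)|_{\kn}|^{1/2}\int_Nf(ln)\,dn\qquad(l\in L).
\]
We call $f$ \emph{very cuspidal} if $f^P=0$ for all proper $P$. Then $\cK_{f,P}=0$, so Lemma \ref{lem const} and (R1) give
\begin{equation}\label{eq decay}
|\cK_f(x)|\le C_k\|f\|_k\,e^{(C-\delta k)|x|}.
\end{equation}
Hence $J_\Gamma(f)=\int_{\Gamma\bs G}\cK_f(x)\,dx$ is a continuous functional on the very cuspidal functions.

\subsection{Sums over nilpotent elements}\label{sec nilp}

Every quasi-unipotent element has conjugates arbitrarily close to its semisimple part, and hence to $K$. So $s^{m_0}=e$ for all $s\in\Sigma_\Gamma$ by Lemma \ref{lem Zass}(b), and $\Sigma_\Gamma$ is finite.

Fix $s\in\Sigma_\Gamma$. For $\eta\in C_c(G)$, put $\tilde\eta(y^{-1}sy)=\int_{G_s}\eta(zy)\,dz$. Unfolding gives, for a function $F$ on $(\Gamma\bs G)\times G$,
\begin{multline}\label{eq unfold}
\int_G\eta(y)\int_{\Gamma\bs Y_s}\sum_{X\in\cN_s(x)}F\bigl(xy,\,y^{-1}s\exp(X)y\bigr)\,dx\,dy\\
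=\int_{\Gamma\bs G}\sum_{\gamma}\tilde\eta(x^{-1}\gamma_{ss}x)\,F(x,x^{-1}\gamma x)\,dx .
\end{multline}
The last sum is over the $\gamma\in\Gamma$ whose semisimple part is conjugate to $s$. Put
\[
\Theta_\psi(x)=\sum_{X\in\cN_s(x)}\psi(X),\qquad\omega(x)=\sum_{X\in\cN_s(x)}(1+|X|)^{-C_1}.
\]
Let $\|\psi\|_k$ be the supremum of $(1+|X|)^{C_2(k+1)}|\partial^\alpha\psi(X)|$ over $X\in\kg_s$ and $|\alpha|\le k$.

\begin{lemma}\label{lem nilp}
For suitable constants $C_1$ and $C_2$, all $r>0$ and all $\psi\in\cD_s$,
\[
\int_{x\in\Gamma\bs Y_s,\ |x|\le r}\omega(x)\,dx\le Ce^{Cr},\qquad
|\Theta_\psi(x)|\le C_k\|\psi\|_k\,e^{-\delta k|x|}\,\omega(x).
\]
\end{lemma}
\begin{proof}
For nilpotent $X$ we have $d(s\exp X)\le C\log(2+|X|)$. So the first estimate follows from \eqref{eq count} and \eqref{eq unfold}, for any nonzero $\eta\geq0$.

For the second we may assume that $|x|$ is large. By (R1) we may take $\epsilon_P(x)\le\epsilon:=e^{-\delta|x|}$. We replace $\Gamma$ and $P$ by their conjugates by $x^{-1}$. Fix a small $\delta'>0$. The terms with $|X|>\epsilon^{-\delta'}$ satisfy the estimate by the decay of $\psi$. So suppose that there is an $X_1\in\cN_s(x)$ with $|X_1|\le\epsilon^{-\delta'}$. By Lemma \ref{lem Zass}(a), $\gamma_1=s\exp(X_1)$ lies in $P$, and so does its semisimple part $s$. For the same reason, $\exp X\in P$ for all $X\in\cN_s(x)$ with $|X|\le\epsilon^{-\delta'}$. It therefore suffices to estimate $\Phi(e)$, where
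\[
\Phi(n)=\sum_u\psi(\log(un))\qquad(n\in N'=N\cap G_s),
\]
and $u$ runs over the unipotent elements of $P\cap G_s$ with $su\in\Gamma$. The function $\Phi$ is left invariant under $L=\Gamma\cap N'$.

The element $s$ lies in a Levi factor of $P$, so it centralises a conjugate of $A$. Since $\kg_s$ has compact centre, $P\cap G_s$ is a proper parabolic subgroup of $G_s$, with unipotent radical $N'$. The annihilator of $\kn'$ corresponds to the Lie algebra of this subgroup, and does not meet $\cE_s$. So $\psi$ has integral zero over every translate of $\kn'$. The map $n\mapsto\log(un)$ identifies $N'$ with $\log u+\kn'$ and preserves measure. Hence $\Phi$ has mean zero.

Next we bound the diameter of $L\bs N'$. The group $\kn_{\mathbb Z}$ generated by $\log\Gamma_N$ is a lattice in $\kn$ preserved by $\Ad(\gamma_1)$. A fixed multiple of it lies in $\log\Gamma_N$, and it has a basis of vectors of length $O(\epsilon)$. The operator
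\[
\bigl(1+\Ad(\gamma_1)+\dots+\Ad(\gamma_1)^{m_0-1}\bigr)^{\dim\kg}
\]
preserves $\kn_{\mathbb Z}$, maps $\kn$ onto $\kn'$, and has norm $O(\epsilon^{-C\delta'})$. For small $\delta'$, it follows that $\log L$ contains a spanning set of $\kn'$ of vectors of length $O(\epsilon^{1/2})$. Iterated commutators of the corresponding elements of $L$ are equally short, and span the quotients of the lower central series. So $\diam(L\bs N')=O(\epsilon^{1/2})$.

On the unit ball of $N'$, the derivatives of $\Phi$ of order $k$ are at most $C_k\|\psi\|_k\omega(x)$. The claim now follows from \eqref{eq Poinc}.
\end{proof}

Lemma \ref{lem nilp} shows that \eqref{eq theta} converges and is continuous in $\psi$. It is $G_s$-invariant because the measure on $Y_s$ is. Invariant polynomials without constant term vanish on nilpotent elements. This proves Proposition \ref{prop theta}.

\section{The heat supertrace}

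\subsection{Dependence on the parameter}

For admissible $G$, a \emph{parameter} is a sum $\Lambda=\Lambda_0+\rho$, with $\Lambda_0$ a character of $T$. In norms, inner products and polynomials we identify it with its differential. Let $\chi_\Lambda$ be the class function on $K$ with
\[
\chi_\Lambda|_T=\frac{\Delta_n}{\Delta_c}\sum_{w\in W_K}\det(w)e^{w\Lambda}.
\]
If $\Lambda$ is the parameter of $W$, this is the supercharacter of $V$. In general, $\chi_\Lambda$ is zero or plus or minus such a supercharacter.

For a finite linear combination $\chi$ of characters of $K$, let $e^{t\square}\chi$ be the same combination of the traces of the heat kernels of $\square$ on the associated bundles. Put
\[
f_{t,\Lambda}=e^{-t|\Lambda|^2}e^{t\square}\chi_\Lambda .
\]
This is the function $f_t$ of Subsection \ref{sec Dirac}. We combine finite propagation speed for $D_W$, as in \cite{CGT}, with local estimates for the elliptic operator $-\Omega+2\Omega_K$ on $G$, where $\Omega_K\geq0$ is the Casimir operator of $K$. For $A\in\mathcal U(\kg)$ of degree $k$ this gives
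\begin{equation}\label{eq Gauss}
|Af_{t,\Lambda}(g)|\le C_A\,(1+|\Lambda|+t^{-1/2})^{C+k}e^{-d(g)^2/8t}.
\end{equation}
The same bound holds for $\kappa_t$, and when left derivatives are included.

Let $P=LN$ be a proper parabolic subgroup, and $K_L=K\cap L$. Under the Harish-Chandra homomorphism, $\square$ corresponds to the analogous operator $\square_L$ on $L$. So $\kappa_t^P$ is the heat kernel of $|\Lambda|^2-\square_L$, and takes values in the span of $\pi(K_L)$. Since $K_L$ fixes a nonzero vector in $\kp$, \eqref{eq str0} shows that $f_{t,\Lambda}$ is very cuspidal. So we can define
\[
E_\Gamma(t,\Lambda)=J_\Gamma(f_{t,\Lambda}).
\]

\subsection{A variation formula}

\begin{proposition}\label{prop var}
There is a finite family of admissible groups $G_i$ with $\dim G_i<\dim G$, lattices $\Gamma_i<G_i$, roots $\beta_i\in R$ and constants $c_i$, such that for all parameters $\Lambda$,
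\[
\frac{\partial}{\partial t}E_\Gamma(t,\Lambda)=\sum_i\sum_{w\in W_K}c_i\det(w)\,a_{i,w}\,t^{-1/2}e^{-ta_{i,w}^2}\,E_{\Gamma_i}(t,(w\Lambda)_i),\qquad a_{i,w}=\frac{(w\Lambda,\beta_i)}{|\beta_i|}.
\]
The compact Cartan subgroup $T_i$ of $G_i$ lies in $T$ and has Lie algebra $\ker\beta_i$. The roots of $G_i$ are the roots of $G$ orthogonal to $\beta_i$. The parameter $(w\Lambda)_i$ has differential $w\Lambda|_{\kt_i}$, and $(w\Lambda)_i-\rho_i$ differs from $(w\Lambda-\rho)|_{T_i}$ by a character independent of $w$ and $\Lambda$.
\end{proposition}

\begin{proof}
Both sides are alternating under $W_K$, so we may assume that $\Lambda$ is the parameter of $W$.

\emph{Step 1: Stokes' theorem.} Let $\kappa'_t$ be the kernel of $D_We^{-tD_W^2}$. For $X\in\kp$, put $\phi_X=\str(c(X)\kappa'_t)$. Differentiating the kernel $\sum_\gamma\kappa'_t(x^{-1}\gamma y)$ in each of its variables gives
\[
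\sum_iX_i\,\cK_{\phi_{X_i}}=-2\,\partial_t\cK_{f_{t,\Lambda}} .
\]
The left hand side is the divergence of a $K$-invariant vector field on $\Gamma\bs G$. We integrate it over the set $\Omega_r$ in (R3).

Consider the face of $P=MAN$, and let $H\in\ka$ be the positive unit vector. The normal component of the vector field at $x=nma_r$ is $\cK_{\phi_H}(x)$. By Lemma \ref{lem const} and (R3), we may replace it by $\cK_{\phi_H,P}(x)$, with a total error that tends to $0$ as $r\to\infty$. The modular function in $\cK_{\phi_H,P}$ cancels the one in the measure on the face. So the flux through the face is a fixed constant times
\begin{equation}\label{eq flux}
\int_{\Gamma_M\bs M_r}\sum_{\gamma\in\Gamma_M}\phi_H^P(m^{-1}\gamma m)\,dm+o(1).
\end{equation}

\emph{Step 2: the constant term.} For $Y\in\kn$, put $Y^\pm=(Y\pm\theta Y)/\sqrt2$. Then $Y\mapsto Y^+$ and $Y\mapsto Y^-$ are $K_M$-equivariant isometries onto the orthogonal complements of $\kk_M$ in $\kk$ and of $\kp_M\oplus\ka$ in $\kp$. Let $\{Y_j\}$ be an orthonormal basis of $\kn$ of eigenvectors of $\ad H$.

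We identify left $N$-invariant sections with functions on $MA$, using the factor $e^{\rho_P}$. Since $Y^-=\sqrt2\,Y-Y^+$, the operator $D_W$ then becomes
\[
\sum_iX_i\otimes c(X_i)+\rho_P(H)c(H)+B,\qquad B=\sum_jc(Y_j^-)\pi(Y_j^+),
\]
where now $\{X_i\}$ is an orthonormal basis of $\kp_M\oplus\ka$.

Every $k\in K_M$ fixes a nonzero $Y\in\kn$. Otherwise $H$ would be central in $\kg_k$, which has a compact Cartan subalgebra. By \eqref{eq str0}, applied to $Y^-$, we have $\str(c(H)c(X)\pi(k))=0$ for all $X\in\kp_M\oplus\ka$. As $\kappa_t^P$ takes values in the span of $\pi(K_M)$, only the term $B$ contributes to $\phi_H^P$. Since $\square_{MA}=\square_M+H^2$, we find
\begin{equation}\label{eq phiP}
\phi_H^P|_M=(4\pi t)^{-1/2}e^{-t|\Lambda|^2}e^{t\square_M}\chi_P,\qquad\chi_P(k)=\str(c(H)B\pi(k)).
\end{equation}

\emph{Step 3: the support of $\chi_P$.} Let $X\in\kp_M$. Then $[Y^+,X]=-[X,Y]^-$, and $\ad X$ is symmetric on $\kn$. So
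\[
c(X)B+Bc(X)=\sum_jc(Y_j^-)c([Y_j^+,X])=\tr(\ad X|_{\kn})=0 .
\]
Thus $c(X)$ commutes with $c(H)B$. By \eqref{eq str0}, $\chi_P(k)=0$ if $k$ fixes a nonzero vector in $\kp_M$.

Elements of $M$ act on $\km_{\mathbb C}$ by inner automorphisms. So if $k$ fixes no such vector, then it centralises a Cartan subalgebra of $\km$ contained in $\kk_M$. Hence $\chi_P=0$, unless $\km$ has a Cartan subalgebra $\kt_M\subset\kk_M$. In that case, $\chi_P$ is supported on the conjugates of the centraliser $T_M$ of $\kt_M$ in $K_M$.

Assume that we are in this case. The centraliser of $\kt_M$ in $\kg$ has the Cartan subalgebra $\kt_M\oplus\ka$, and also a compact Cartan subalgebra. So it equals $\kt_M\oplus\mathfrak{sl}(2,\R)$. We take $Y_0$ to be a unit vector in $\kn\cap\mathfrak{sl}(2,\R)$, and put $Z_0=Y_0^+$. After conjugation by $K$, we have $\kt=\kt_M\oplus\R Z_0$.

Centralisers of tori in connected compact groups are connected, so $T_M\subset T$. Therefore $T_M$ fixes $H$, $Z_0$ and $Y_0^-$. Let $\beta\in R_n^+$ be the root that belongs to the plane spanned by $H$ and $Y_0^-$. Then $\kt_M=\ker\beta$. By a Cayley transform, the roots of $M$ are the roots of $G$ orthogonal to $\beta$.

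Every element of $T_M$ acts on $\km$ in the same way as some element of $\exp\kt_M$. So $M^+=T_MM^0$ is admissible. It is a normal subgroup of $M$ of finite index, and $e^{t\square_M}\chi_P$ is supported in it.

\emph{Step 4: the values of $\chi_P$ on $T_M$.} Let $\chi_W$ be the character of $W$, and let $\Delta'_n$ be $\Delta_n$ with the factor of $\beta$ removed. For $h\in T$, put
\[
\zeta(h)=\str\bigl(c(H)c(Y_0^-)\pi(h)\bigr)=\pm i\,\bigl((e^{\beta/2}+e^{-\beta/2})\Delta'_n\chi_W\bigr)(h).
\]
Let $k\in T_M$ be such that $1-\Ad(k)$ is invertible on the orthogonal complement of $\kt_M\oplus\mathfrak{sl}(2,\R)$. Such elements are dense in $T_M$. The term $j=0$ in $\chi_P(k)$ is $(Z_0\zeta)(k)$.

For $j\neq0$, put $U_j=(1-\Ad(k))^{-1}Y_j$. Then $\pi(Y_j^+)\pi(k)=[\pi(U_j^+),\pi(k)]$, so the $j$th term is
\[
-\str\Bigl(\bigl(c([U_j^+,H])c(Y_j^-)+c(H)c([U_j^+,Y_j^-])\bigr)\pi(k)\Bigr)=-\langle[U_j^+,Y_j^-],Y_0^-\rangle\,\zeta(k).
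\]
Here we used \eqref{eq str0} with the vectors $H$ and $Y_0^-$. If $U,Y\in\kn$ lie in one eigenspace of $\ad H$, then expanding the brackets and comparing eigenvalues gives
\begin{equation}\label{eq brackets}
-\langle[U^+,Y^-],Y_0^-\rangle=\langle U^+,[Z_0,Y^+]\rangle=-\langle U^-,[Z_0,Y^-]\rangle=2^{-1/2}\langle U,[Y_0,\theta Y]\rangle .
\end{equation}
Since $[Z_0,\km]\perp\km$, we have
\[
\sum_{j\ne0}\langle U_j^+,[Z_0,Y_j^+]\rangle=\tr\bigl((1-\Ad(k)^{-1})^{-1}\ad Z_0\,|_{\kk/\kt}\bigr)=2(Z_0\log\Delta_c)(k).
\]
In the same way, $\sum_{j\neq0}\langle U_j^-,[Z_0,Y_j^-]\rangle=2(Z_0\log\Delta'_n)(k)$. By \eqref{eq brackets}, it follows that $Z_0\log\Delta'_n=-Z_0\log\Delta_c$ at $k$, and that $\chi_P=Z_0\zeta+2\zeta\,Z_0\log\Delta_c$. The function $e^{\beta/2}+e^{-\beta/2}$ has derivative zero on $T_M$. So
\[
\chi_P=\pm i\,(e^{\beta/2}+e^{-\beta/2})\frac{\Delta'_n}{\Delta_c}\,Z_0(\Delta_c\chi_W)
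=\pm i\,(e^{\beta/2}+e^{-\beta/2})\frac{\Delta'_n}{\Delta_c}\sum_{w\in W_K}\det(w)\,(w\Lambda)(Z_0)\,e^{w\Lambda}.
\]

\emph{Step 5: conclusion.} The spans of the $Y_j^+$ and of the $Y_j^-$, for $j\neq0$, are isomorphic $T_M$-modules. So on a cover of $T_M$, the quotient $\Delta'_n/\Delta_c$ is a locally constant multiple of the corresponding quotient for $M$. We expand the locally constant factors in characters, and average over the Weyl group of $K_M^0$. This writes $\chi_P|_{K\cap M^+}$ as a combination, with coefficients independent of $\Lambda$, of sums
\[
\sum_w\det(w)(w\Lambda,\beta)\,\chi_{(w\Lambda)_i}
\]
as in the statement. Note that $|\Lambda|^2=|(w\Lambda)_i|^2+(w\Lambda,\beta)^2/|\beta|^2$.

Finally, $\Gamma_M\bs M$ is a finite union of $M^+$-orbits. Insert \eqref{eq phiP} into \eqref{eq flux}, and let $r\to\infty$, using \eqref{eq decay} for $M^+$. This gives the claim, with the groups $M^+$ as the $G_i$ and the lattices $m^{-1}\Gamma_Mm\cap M^+$ as the $\Gamma_i$.
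\end{proof}

\subsection{Small time}\label{sec small}

An \emph{exponential polynomial} is a finite sum $\sum_je^{\Lambda-\rho}(s_j)Q_j(\Lambda)$, with $s_j\in T$ and polynomials $Q_j$. Fix a finite-dimensional representation $\sigma$ of $G$ that has finite kernel and is unitary on $K$. For example, take the sum of $\Ad$ and a faithful representation of $G/G_1$. For a finite set $\mathcal Z$ of complex numbers of modulus $1$, let $\Sigma(\mathcal Z)$ be the finite set of $s\in T$ such that all eigenvalues of $\sigma(s)$ lie in $\mathcal Z$.

\begin{lemma}\label{lem local}
Let $\mathcal Y\subset G$. Suppose that all eigenvalues of $\sigma(g)$ lie in $\mathcal Z$ whenever $g\in\mathcal Y$ and $d(g)\le\epsilon_0$. Then for all $a,b>0$ there is an $l$ with the following property. If $\chi$ is a finite linear combination of characters of $K$ and $\chi|_T$ vanishes to order $l$ on $\Sigma(\mathcal Z)$, then
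\[
\sup_{g\in\mathcal Y}e^{ad(g)}|(e^{t\square}\chi)(g)|=O(t^b)\qquad(t\to0).
\]
\end{lemma}
\begin{proof}
By Gaussian decay, we only need to consider $g=k\exp X\in\mathcal Y$ with $X\in\kp$ and $|X|\le t^{1/4}$. Each step in the transport equations for the heat coefficients \cite[\S2.5]{BGV} involves at most two elements of $\kk$. So
\[
(e^{t\square}\chi)(k\exp X)=t^{-q}e^{-|X|^2/4t}\sum_{j\le q+b}t^j\,(A_j(X)\chi)(k)+O(t^b),
\]
where $A_j(X)\in\mathcal U(\kk_{\mathbb C})$ has degree at most $2j$, is smooth in $X$, and is independent of $\chi$. The eigenvalues of $\sigma(k)$ are within $O(|X|^{1/\dim\sigma})$ of $\mathcal Z$. So $k$ is within $O(t^{1/(4\dim\sigma)})$ of a $K$-conjugate of an element of $\Sigma(\mathcal Z)$. If $l$ is large, every term is $O(t^b)$.
\end{proof}

We draw a consequence. Let $\ell$ be a linear functional on the span of the $\chi_\Lambda$ that vanishes on all $\chi$ as in the lemma, for some $l$. If a combination of the numerators $\sum_w\det(w)e^{w\Lambda-\rho}$ vanishes to order $l+\#R_c^+$ on $\Sigma(\mathcal Z)$, then the same combination of the $\chi_\Lambda$ vanishes to order $l$. So $\ell$ depends only on a finite jet of the numerator at finitely many points. Hence
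\begin{equation}\label{eq jets}
\Lambda\mapsto\ell(\chi_\Lambda)\text{ is an exponential polynomial with all }s_j\in\Sigma(\mathcal Z).
\end{equation}

For a sequence $\mathbf b=(\beta_1,\dots,\beta_k)$ of mutually orthogonal roots, define $I_t(\Lambda;\mathbf b)$ recursively. Put $I_t(\Lambda;\emptyset)=1$, and
\[
I_t(\Lambda;\mathbf b)=\int_0^ta_1r^{-1/2}e^{-ra_1^2}\,I_r(\Lambda;\beta_2,\dots,\beta_k)\,dr,\qquad a_1=\frac{(\Lambda,\beta_1)}{|\beta_1|}.
\]
This makes sense for all $\Lambda\in i\kt^*$ and $t\in[0,\infty]$. The following properties are immediate.
\begin{itemize}
\item $|I_t|\le\pi^{k/2}$, and $|I_\infty-I_t|\le Ce^{-ta_1^2}$.
\item $I_t$ is odd under the reflection in each $\beta_i$.
\item $I_\infty$ is positively homogeneous of degree $0$, and continuous where all $(\Lambda,\beta_i)\neq0$.
\end{itemize}

\begin{proposition}\label{prop struct}
There are finitely many elements $s_j\in T$ of finite order, polynomials $Q_j$ and sequences $\mathbf b_j$ such that for all parameters $\Lambda$ and all $t>0$,
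\[
E_\Gamma(t,\Lambda)=\sum_je^{\Lambda-\rho}(s_j)\,Q_j(\Lambda)\,I_t(\Lambda;\mathbf b_j).
\]
In particular, $E_\Gamma(\infty,\Lambda)=\lim_{t\to\infty}E_\Gamma(t,\Lambda)$ exists.
\end{proposition}
\begin{proof}
We use induction on $\dim G$. By Proposition \ref{prop var} and the induction hypothesis, $\partial_tE_\Gamma$ is integrable near $t=0$, and $E_\Gamma(t,\Lambda)-E_\Gamma(0,\Lambda)$ has the required form. So it remains to consider $E_\Gamma(0,\Lambda)=\ell(\chi_\Lambda)$, where
\[
\ell(\chi)=\lim_{t\to0}J_\Gamma(e^{t\square}\chi).
\]
By \eqref{eq decay} and \eqref{eq Gauss}, there is an $a$, independent of $\chi$, such that the region $|x|\geq a\log(1/t)$ contributes $o(1)$ to $J_\Gamma(e^{t\square}\chi)$. Let $\mathcal Y$ be the set of all conjugates of elements of $\Gamma$. By \eqref{eq count}, the remaining region contributes at most
\[
Ct^{-Ca}\sup_{g\in\mathcal Y}e^{C_0d(g)}|(e^{t\square}\chi)(g)|.
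\]
By Lemma \ref{lem Zass}(b), we can apply Lemma \ref{lem local} with $\mathcal Z$ the set of $m_0$th roots of unity. So \eqref{eq jets} applies to $\ell$, and the elements of $\Sigma(\mathcal Z)$ have finite order.
\end{proof}

\subsection{Large time}

We return to the group $G$ of the introduction, and to the parameter $\Lambda$ of $W$.

\begin{lemma}\label{lem gap}
On $(L^2_c\otimes V)^K$, we have $(D_W^\Gamma)^2\geq\min_{\alpha\in R}(\Lambda,\alpha)^2/|\alpha|^2$.
\end{lemma}
\begin{proof}
By Langlands' theorem \cite{Lan,OW81}, $L^2_c$ is a direct integral of representations $\mathrm{Ind}_P^G(\varrho)$, with $P=LN$ proper and $\varrho$ an irreducible unitary representation of $L$. On the space $(\mathrm{Ind}_P^G(\varrho)\otimes V)^K=(\varrho\otimes V)^{K_L}$, the operator $D_W^2$ is the scalar $|\Lambda|^2-\varrho(\square_L)$. Suppose that this space is nonzero.

Let $\kt_L$ be a Cartan subalgebra of $\kk_L$; we may assume that it lies in $\kt$. Write $S_U$ for the spinor module of a Euclidean space $U$. As a $\kk_L$-module, $V$ is a multiple of $S_{\kp_L}\otimes S_{\kn}\otimes W$. The square of the Dirac operator of $L$ is nonnegative. So Parthasarathy's formula for $L$ gives
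\[
\varrho(\square_L)\le|\mu+\rho_{K_L}|^2
\]
for some highest weight $\mu$ of $S_{\kn}\otimes W$.

Since $\kn\cong\kk/\kk_L$, the element $\mu+\rho_{K_L}$ is the restriction to $\kt_L$ of a weight of $S_{\kk/\kt}\otimes W$. Such weights lie in the convex hull of $W_K\Lambda$. The centraliser of $\kt_L$ in $\kg$ contains $\kt$ and the split centre of $L$, so some root $\beta$ vanishes on $\kt_L$. Hence $|\mu+\rho_{K_L}|^2\le|\Lambda|^2-\min_w(w\Lambda,\beta)^2/|\beta|^2$.
\end{proof}

\begin{proposition}\label{prop large}
The limit \eqref{eq r} exists, and $E_\Gamma(\infty,\Lambda)=\ind(D_W^\Gamma)+r(W)$. If $\Lambda$ is regular, then $D_W^\Gamma$ is Fredholm and $r(W)=0$.
\end{proposition}
\begin{proof}
Let $\cK_t$ be the heat kernel of $(D_W^\Gamma)^2$, so that $\str\cK_t(x,x)=\cK_{f_t}(x)$. By Lemma \ref{lem traces}, the discrete part of $\cK_t$ is integrable on the diagonal, and its supertrace is the index. So the first claim follows from Proposition \ref{prop struct}.

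Let $\Lambda$ be regular. The spectrum on $(L^2_d\otimes V)^K$ is discrete, with finite multiplicities. So by Lemma \ref{lem gap}, $D_W^\Gamma$ is Fredholm, and the nonzero spectrum of its square is at least some $b>0$. Let $\cK_\infty$ be the kernel of the projection onto $\ker D_W^\Gamma$. For $t\geq1$, the spectral theorem, \eqref{eq count} and \eqref{eq Gauss} give
\[
|\str(\cK_t-\cK_\infty)(x,x)|\le e^{-b(t-1)}\tr\cK_1(x,x)\le Ce^{-bt}\nu(x).
\]
By (R2), the integral of this over $|x|\le at$ tends to $0$, for every $a>0$.

By \eqref{eq Gauss}, $\|f_t\|_k\le C_ke^{C_kt}$. Fix $k$ so that the exponent in \eqref{eq decay} is negative, and then take $a$ large. Then the integral of $|\cK_{f_t}|$ over $|x|>at$ also tends to $0$. So $E_\Gamma(\infty,\Lambda)=\int\str\cK_\infty(x,x)\,dx=\ind(D_W^\Gamma)$.
\end{proof}

\section{Large weights}

In this section $\Lambda$ is a fixed regular parameter, and $n$ runs through the odd positive integers. Then $n\Lambda$ is also a parameter. We call a family \emph{negligible} if it is $O(n^{-\infty})$ in every seminorm of the relevant Schwartz space.

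Fix $\varphi_0\in C_c^\infty(G)$, equal to $1$ near $K$ and supported where $d\le\epsilon_0$. Put
\[
F_n=f_{1/n,\,n\Lambda},\qquad u_n=\varphi_0F_n .
\]
By \eqref{eq Gauss}, $\|F_n\|_k\le C_kn^{C+k}$, and $F_n-u_n$ is negligible.

\subsection{Microlocalisation and descent}

We use semiclassical wave front sets \cite{Zw}, with Planck's constant $1/n$. We trivialise $T^*G$ by left translation, so that $X/n$ has symbol $\xi(X)$, for $X\in\kg$ and $\xi\in i\kg^*$.

\begin{lemma}\label{lem WF}
The family $u_n$ is microlocalised in the compact set
\[
\{(k,\xi);\ k\in K,\ \xi\in\Ad^*(K)\Lambda,\ \Ad^*(k)\xi=\xi\}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq Gauss}, $u_n$ is negligible outside every neighbourhood of $K$. The $K$-types of $F_n$ have highest weights $n\Lambda+O(1)$. Let $z$ be the symmetrisation of a homogeneous invariant polynomial $z_0$ of degree $m$ on $i\kk^*$. Then for all $l$,
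\[
(n^{-m}z-z_0(\Lambda))^lF_n=O(n^{C-l})\quad\text{in }L^2(G).
\]
Let $\Omega_{\kp}=\sum_iX_i^2=\Omega-\Omega_K$. On the bundle with parameter $n\Lambda$, this operator equals $-D_W^2$ plus an endomorphism of norm $O(n)$ that commutes with $D_W^2$. Also $\|D_W^{2l}e^{-D_W^2/2n}\|\le C_ln^l$. Hence
\[
(n^{-2}\Omega_{\kp})^lF_n=O(n^{C-l})\quad\text{in }L^2(G).
\]
The same estimate then holds for the operator $n^{-2}(\Omega_K-\Omega_{\kp})-|\Lambda|^2$, which is elliptic at infinity in the fibres. By elliptic parametrices, $u_n$ is microlocalised where $\xi|_{\kp}=0$ and $\xi|_{\kk}\in\Ad^*(K)\Lambda$. Finally, $F_n$ is annihilated by the vector fields that generate conjugation by $K$. Their symbols vanish at such a point $(k,\xi)$ only if $\Ad^*(k)\xi=\xi$.
\end{proof}

Fix $s\in T$. We use Harish-Chandra's descent to $\kg_s$ \cite[Part II]{Var}. There is a smooth $G_s$-invariant function $\varphi$ on $\kg_s$, equal to $1$ near $0$, with the following properties.
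\begin{itemize}
\item The map $(y,X)\mapsto y^{-1}s\exp(X)y$ is proper on $G_s\bs(G\times\supp\varphi)$.
\item For $X\in\supp\varphi$, the centraliser of $s\exp X$ in $\kg$ is the centraliser of $X$ in $\kg_s$.
\item Near $\supp\varphi$ there is an invariant analytic function $j$ with $j(0)=1$, such that for small $X\in\kt$,
\[
\Delta(s\exp X)=\Delta^s\,\varpi_s(X)j(X),\qquad\varpi_s=\prod_{\alpha\in R_s^+}\alpha,\qquad\Delta^s=e^\rho(s)\prod_{\alpha\in R^+\setminus R_s}(1-e^{-\alpha}(s)).
\]
\end{itemize}
Here $s$ is lifted to a double cover of $T$ if necessary. By invariance, $\varphi=j=1$ on all nilpotent elements. Choose $\eta\in C_c(G)$ such that $\int_{G_s}\eta(zy)\,dz=1$ whenever $y^{-1}s\exp(X)y\in\supp\varphi_0$ for some $X\in\supp\varphi$. Put
\[
\psi_{n,y}(X)=\varphi(X)j(X)\,u_n(y^{-1}s\exp(X)y),\qquad\psi_n=\int_G\eta(y)\psi_{n,y}\,dy .
\]
For $y\in\supp\eta$, these functions are supported in a fixed compact subset of $\kg_s$.

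\begin{lemma}\label{lem cut}
There is a $\varphi_1\in C_c^\infty(\cE_s)$ with the following property. Define $\psi'_{n,y}\in\cD_s$ by $\hat\psi'_{n,y}(\xi)=\varphi_1(\xi/n)\hat\psi_{n,y}(\xi)$. Then $\psi_{n,y}-\psi'_{n,y}$ is negligible, and $\|\psi'_{n,y}\|_k\le C_kn^{C+k}$, uniformly in $y\in\supp\eta$.
\end{lemma}
\begin{proof}
The family $\psi_{n,y}$ is microlocalised in the pull-back of the set in Lemma \ref{lem WF}. Let $(k,\xi)$ lie in that set, with $k=y^{-1}s\exp(X)y$ and $X\in\supp\varphi$. Put $\xi'=\Ad^*(y)\xi$. Since $\Lambda$ is regular, the stabiliser of $\xi'$ in $G$ is a compact Cartan subgroup $T'$. It contains $s\exp X$. So $\kt'\subset\kg_s$, and $\kt'$ commutes with $X$. Hence $\xi'\in\cE_s$ and $\ad^*(X)\xi'=0$. The pull-back of $\xi$ is therefore $\xi'$ itself.

These covectors $\xi'$ form a compact subset of $\cE_s$, and we take $\varphi_1=1$ near it. The last estimate holds because it holds for $\psi_{n,y}$, by \eqref{eq Gauss}.
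\end{proof}

\subsection{Asymptotic formulas}

Put $\psi'_n=\int_G\eta(y)\psi'_{n,y}\,dy$.

\begin{proposition}\label{prop asym loc}
For every nilpotent functional $\vartheta$ on $\cD_s$,
\[
\vartheta(\psi'_n)=L_s(\vartheta;n\Lambda)+O(n^{-\infty}).
\]
\end{proposition}
\begin{proof}
For a Schwartz function $\psi$ on $\kg_s$ and regular $X\in\kt$, put
\[
\mathcal F_\psi(X)=\varpi_s(X)\int_{G_s}\psi(\Ad(z^{-1})X)\,dz .
\]
By Harish-Chandra's estimates \cite{Var}, $\sup|\mathcal F_\psi|$ is bounded by a Schwartz seminorm of $\psi$. Likewise, $\sup_{h}|\Delta(h)\int_Gf(x^{-1}hx)\,dx|$, over regular $h\in T$, is bounded by a continuous seminorm of $f\in\cS(G)$.

For regular $h\in T$, the integral $\int_Gf_{t,\Lambda}(x^{-1}hx)\,dx$ is independent of $t$, by \eqref{eq pairing}. The only fixed point of $h$ in $G/K$ is $eK$. So letting $t\to0$ gives the Atiyah--Bott term $\chi_\Lambda(h)/\det(1-\Ad(h)|_{\kp})$, which equals $(-1)^q\Delta(h)^{-1}\sum_w\det(w)e^{w\Lambda}(h)$. We apply this to $n\Lambda$, and use that $F_n-u_n$ and $\psi_n-\psi'_n$ are negligible. This gives, uniformly for almost all $X$ near $0$,
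\begin{equation}\label{eq F1}
\mathcal F_{\psi'_n}(X)=\frac{(-1)^q}{\Delta^s}\sum_{w\in W_K}\det(w)\,e^{nw\Lambda}(s)\,e^{nw\Lambda(X)}+O(n^{-\infty}).
\end{equation}

Let $m_n$ be the $W_s$-invariant measure on $i\kt^*$ such that $\int\hat\psi'_nv\,d\xi=\int v\,dm_n$ for all continuous invariant functions $v$ on $\cE_s$. By Rossmann's formula \cite{Ros}, the Fourier transform of the orbit of $X$ is given on $\cE_s$ by
\[
\int_{G_s}e^{\mu(\Ad(z^{-1})X)}\,dz=\frac{(-1)^{q_s}}{\varpi_s(X)}\sum_{w\in W_s}\frac{e^{w\mu(X)}}{d^s_{w\mu}}.
\]
(For disconnected $G_s$, sum the formula for its identity component over the components.) Therefore
\begin{equation}\label{eq F2}
\mathcal F_{\psi'_n}(X)=(-1)^{q_s}|W_s|\int e^{\mu(X)}\frac{dm_n(\mu)}{d^s_\mu},\qquad
\vartheta(\psi'_n)=\int p_\vartheta(\mu)\frac{dm_n(\mu)}{d^s_\mu}.
\end{equation}

Let $\varphi_2\in C_c^\infty(i\kt^*)$ be supported off the walls of $R_s$. We take it equal to $1$ on $W_K\Lambda$ and on all points conjugate to elements of $\supp\varphi_1$. Write
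\[
p_\vartheta(\mu)\varphi_2(\mu/n)=\int_{\kt}e^{\mu(X)}k_n(X)\,dX .
\]
The $L^1$-norm of $k_n$ is $O(n^C)$, and it is $O(n^{-\infty})$ outside any neighbourhood of $0$. By \eqref{eq F2},
\[
\vartheta(\psi'_n)=\frac{(-1)^{q_s}}{|W_s|}\int_{\kt}k_n(X)\mathcal F_{\psi'_n}(X)\,dX .
\]
Since $\sup|\mathcal F_{\psi'_n}|=O(n^C)$, we may substitute \eqref{eq F1} on all of $\kt$. The result is \eqref{eq L} at $n\Lambda$.
\end{proof}

\begin{proposition}\label{prop asym}
We have $E_\Gamma(1/n,n\Lambda)=\sum_{s\in\Sigma_\Gamma}L_s(\vartheta_s;n\Lambda)+O(n^{-\infty})$.
\end{proposition}
\begin{proof}
All equalities in this proof hold up to $O(n^{-\infty})$. Let $a$ be a large constant. By \eqref{eq decay} and the bound $\|F_n\|_k\le C_kn^{C+k}$, we may restrict the integral $J_\Gamma(F_n)$ to $|x|\le a\log n$. By \eqref{eq count}, we may then replace $F_n$ by $u_n$. By Lemma \ref{lem Zass}(b), only quasi-unipotent elements contribute to $\cK_{u_n}$. So \eqref{eq unfold} gives
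\[
E_\Gamma(1/n,n\Lambda)=\sum_{s\in\Sigma_\Gamma}\int_G\eta(y)\int_{x\in\Gamma\bs Y_s,\ |xy|\le a\log n}\Theta_{\psi_{n,y}}(x)\,dx\,dy,
\]
where $\eta$ and $\psi_{n,y}$ depend on $s$. By Lemma \ref{lem cut} and the first estimate in Lemma \ref{lem nilp}, we may replace $\psi_{n,y}$ by $\psi'_{n,y}$. By both estimates in Lemma \ref{lem nilp}, we may then drop the condition on $|xy|$, if $a$ is large enough. What remains is $\sum_s\vartheta_s(\psi'_n)$, and Proposition \ref{prop asym loc} applies.
\end{proof}

\subsection{Proofs of the index theorems}\label{sec proofs}

\begin{proof}[Proof of Theorem \ref{thm orb}]
By \eqref{eq pairing}, the pairing equals $\tau_g(f_{t,\Lambda})$ for all $t$. If $s$ is not elliptic, then $d$ has a positive lower bound on the conjugacy class of $g$. By \eqref{eq orb growth} and \eqref{eq Gauss}, $\tau_g(f_{t,\Lambda})$ tends to $0$ as $t\to0$.

Now let $s\in T$. We apply Lemma \ref{lem local} to the conjugacy class of $g$. By \eqref{eq orb growth} and \eqref{eq jets}, the pairing is an exponential polynomial in $\Lambda$. So is $L_s(\mu_X;\Lambda)$, because $p_{\mu_X}$ is a polynomial. Let $\Upsilon(\Lambda)$ be their difference.

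For regular $\Lambda$, we have $\tau_g(u_n)=\mu_X(\psi_n)$, and $\mu_X$ is tempered. So $\Upsilon(n\Lambda)=O(n^{-\infty})$ by Proposition \ref{prop asym loc}. As a function of odd $n$, the number $\Upsilon(n\Lambda)$ is a finite sum of terms $z^nQ(n)$, with $|z|=1$ and $Q$ a polynomial. Such a sum tends to $0$ only if it vanishes identically. So $\Upsilon(\Lambda)=0$. Thus the exponential polynomial $\Upsilon(\Lambda)\prod_{\alpha\in R^+}(\Lambda,\alpha)$ is zero, and hence so is $\Upsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Put $L(\Lambda)=\sum_{s\in\Sigma_\Gamma}L_s(\vartheta_s;\Lambda)$. By Proposition \ref{prop large} and Lemma \ref{lem traces}, parts (a) and (b) follow if we prove that
\begin{equation}\label{eq goal}
E_\Gamma(\infty,\Lambda)=L(\Lambda)
\end{equation}
for all $\Lambda$. Let $m$ be a common multiple of the orders of the elements of $\Sigma_\Gamma$ and of the $s_j$ in Proposition \ref{prop struct}. Fix a coset $\mathcal C$ of $m\hat T$ in the set of parameters. On $\mathcal C$, all exponential factors on both sides of \eqref{eq goal} are constant. Since $2\Lambda\in\hat T$, the coset $\mathcal C$ is preserved under multiplication by integers $n\equiv1\bmod2m$.

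Let $\Lambda\in\mathcal C$ be regular, and let $n\equiv1\bmod2m$. Because $I_\infty$ is homogeneous of degree $0$, Proposition \ref{prop struct} shows that $E_\Gamma(\infty,n\Lambda)$ is a polynomial in $n$. So is $L(n\Lambda)$. The estimate for $I_\infty-I_t$ gives
\[
E_\Gamma(\infty,n\Lambda)-E_\Gamma(1/n,n\Lambda)=O(n^Ce^{-\delta n}).
\]
By Proposition \ref{prop asym}, the two polynomials differ by $O(n^{-\infty})$, so they are equal. Taking $n=1$ proves \eqref{eq goal} for regular $\Lambda$.

With the exponential factors fixed at their values on $\mathcal C$, both sides of \eqref{eq goal} extend to functions on $i\kt^*$. On the regular set, each is a finite sum of continuous, positively homogeneous functions. We have just seen that their homogeneous components agree at the regular points of $\mathcal C$. The rays through these points are dense, so the two functions agree on the whole regular set.

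At any point $\Lambda$, each of the two functions equals the limit of its averages over small balls centred at $\Lambda$. For $L$, this holds by the definition of $p_\vartheta$ on the walls. For a term $Q(\Lambda)I_\infty(\Lambda;\mathbf b)$, it holds by continuity if $(\Lambda,\beta_i)\neq0$ for all $i$. If $(\Lambda,\beta_i)=0$ for some $i$, then $I_\infty$ is bounded and odd under the reflection in $\beta_i$, so the value and the limit are both zero. This proves \eqref{eq goal} for all $\Lambda$.

For part (c), we use Arthur's trace formula for $\tilde f_t$. It holds for this function by \cite[Theorem 5.1]{FL} and \cite[Corollary 1]{FLM}. Since $f_t$ is very cuspidal, the terms of proper parabolic subgroups in Arthur's truncated kernel vanish. By strong approximation, the geometric side is therefore $E_\Gamma(t,\Lambda)$.

By \cite[Corollary 1]{FLM}, the spectral side is $\ind(D_W^\Gamma)+\tau_{\res}(f_t)$ plus finitely many integrals
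\[
\int_{i\ka_L^*}\Tr\bigl(B(\mu)\rho(P,\mu,\tilde f_t)\bigr)\,d\mu,\qquad\dim\ka_L>0 .
\]
The operators $B(\mu)$ are independent of $t$, and the integrals converge absolutely in the trace norm. Consider an irreducible summand of $\rho(P,\mu)$ on which $\tilde f_1$ acts nontrivially. On it, $D_W^2$ acts as $|\mu|^2$ plus its nonnegative value at $\mu=0$. So for $t\geq1$, the operator $\rho(P,\mu,\tilde f_t)$ is $\rho(P,\mu,\tilde f_1)$ times an operator of norm at most $e^{-(t-1)|\mu|^2}$. By dominated convergence, the integrals tend to $0$ as $t\to\infty$.

By \eqref{eq pairing}, $\tau_{\res}(f_t)=\langle\tau_{\res},\ind_G(D_W)\rangle$ for all $t$. Part (c) now follows from Proposition \ref{prop large}.
\end{proof}

\end{document}
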